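\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}

\begin{document}

\title{Codimension one Anosov actions of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study codimension one Anosov actions of a nilpotent Lie group of dimension $k$ on a closed manifold of dimension $k+n$, with $n\geq 3$. We show that the strong foliations of a faithful action of $\RR^k$, $k\geq 2$, are jointly integrable. We then deduce the generalized Verjovsky conjecture of Barbot and Maquera for every $k\geq 2$: such an action, of class $C^1$, is topologically conjugate to the suspension of an affine action of $\ZZ^k$ on $\TT^n$, and the conjugacy is smooth when the action is smooth. Finally, we return to nilpotent groups. Up to a double covering, a smooth action is a Nil-extension over:
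\begin{itemize}
\item either an Anosov flow,
\item or the suspension of an affine action of $\ZZ^r$ on $\TT^n$, with $2\leq r\leq n-1$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Let a Lie group $G$ of dimension $k$ act locally freely on a closed manifold $M$ of dimension $n+k$. One calls the action \textit{Anosov} when some one-parameter subgroup of $G$ is normally hyperbolic to the orbits, and \textit{of codimension one} when the corresponding unstable bundle is a line bundle. The analogous diffeomorphisms are all conjugate to toral automorphisms, by the work of Franks and Newhouse \cite{Fr,Ne}. For flows with $n\geq 3$, Verjovsky proved transitivity \cite{Ve} and conjectured that, up to orbit equivalence, there are only suspensions (see \cite{Pl1,Gh} for partial results).

Barbot and Maquera extended Verjovsky's transitivity theorem to actions of $\RR^k$ in \cite{BM1}. They were led to the following statement (see \cite{BM2,BM3}).

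\medskip
\noindent\textbf{Generalized Verjovsky Conjecture.} \textit{If $n\geq 3$, a faithful Anosov action of $\RR^k$ of codimension one is topologically conjugate to the suspension of an Anosov action of $\ZZ^k$.}
\medskip

They add in \cite{BM2} that the conjugacy should be smooth when $k\geq 2$. In \cite{BM3} they show that a codimension one Anosov action of a nilpotent group is a Nil-extension over an action of an abelian group. They identify the latter as a flow when $n=2$, and leave it undetermined when $n\geq 3$.

The conjecture has been studied under additional hypotheses. An orbit equivalence with a suspension is obtained in \cite{BM2} when the action preserves a volume and the sum of the strong bundles is $C^1$. Lopes, Maquera and Var\~ao \cite{LMV} obtain a suspension when one of the strong foliations is not minimal. The classification theorems of Matsumoto \cite{Mat} and of Spatzier and Vinhage \cite{SV} require many Anosov elements and a splitting of the normal bundle into invariant lines. On the other hand, Fenley, Mann and Potrie \cite{FMP} have recently shown that the conjecture is false for $k=1$.

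In this paper we prove it in all the remaining cases, together with its smooth version (Theorem \ref{thm:main}): \textit{for $k\geq 2$ and $n\geq 3$, a faithful $C^1$ Anosov action of $\RR^k$ of codimension one is topologically conjugate to the suspension of an affine action on $\TT^n$, and the conjugacy can be taken $C^\infty$ if the action is $C^\infty$.} Only one Anosov element is assumed, and no invariant volume. This determines the base in the theorem of \cite{BM3}: when the unstable bundle is orientable, a smooth codimension one Anosov action of a nilpotent group is a Nil-extension either over a flow or over one of these affine models (Theorem \ref{thm:nil}). We do not classify the flows.

In Section \ref{sec:minimal} we show that the weak foliations are minimal. For smooth actions this follows from \cite{BM1,BM3}. We give a short proof, valid for $C^1$ actions of $\RR^k$, which adapts the method of Newhouse and Verjovsky.

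The main argument is in Section \ref{sec:abelian}. It concerns the holonomy of the strong stable foliation, read on the weak unstable leaf of a compact orbit. A holonomy map which is close to the identity cannot fix any orbit of this transversal, unless it is trivial. On the other hand, when $k\geq 2$ the isotropy group of the compact orbit provides a dense group of dilations, and commutators with these dilations are close to the identity. The two facts together force every holonomy map to respect the strong unstable leaves.

Several ingredients are borrowed. We linearize the dilations with a measure of Margulis type \cite{Mar}, built by Plante's averaging method \cite{Pl2}; compare \cite{Hi} for diffeomorphisms and \cite{CR,Hum} for actions. We produce translations by the renormalization procedure of Nakai and Rebelo \cite{Na,Re}. The use of freeness is modelled on H\"older's theorem on free actions on the line. The passage from joint integrability to a fibration follows \cite{Ti,Pl1}, and the smoothness of the conjugacy on the fiber is the theorem of Rodriguez Hertz and Wang \cite{RHW}.

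Section \ref{sec:nil} deals with nilpotent groups.

\section{Preliminaries}

\subsection{Definitions and notations}

The manifold $M$ is closed, connected, Riemannian and of dimension $n+k$. The group $G$ is a simply connected nilpotent Lie group of dimension $k$, and $\phi$ is a locally free action of $G$ on $M$. We write $gx$ for $\phi(g,x)$, $\Delta_x$ for the isotropy group of $x$, and $T\cO$ for the bundle tangent to the orbits. The action is \textit{faithful} if no element $g\neq e$ acts trivially.

We assume that $\phi$ is \textit{Anosov}. Thus there are a one-parameter subgroup $(a^t)$ of $G$, a continuous $a^t$-invariant splitting $TM=E^{ss}\oplus T\cO\oplus E^{uu}$ and constants $C,\kappa>0$ such that
$$\|Da^t|_{E^{ss}}\|\leq Ce^{-\kappa t},\qquad \|Da^{-t}|_{E^{uu}}\|\leq Ce^{-\kappa t}\qquad (t\geq 0).$$

\begin{center}
\textbf{Convention:} $\dim E^{uu}=1$ and $n\geq 3$.\\
The action is $C^1$ if $G=\RR^k$, and $C^\infty$ otherwise.
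\end{center}

\subsection{Anosov actions}

We use the following basic facts. They come from \cite{HPS} and, for nilpotent groups, from \cite[Theorems 1, 2, 3 and Proposition 7]{BM3}.

\begin{enumerate}
\item[(A1)] The splitting is $G$-invariant. The bundles $E^{ss}$, $E^{uu}$ are tangent to continuous $G$-invariant foliations $\cF^{ss}$, $\cF^{uu}$, with $C^1$ leaves homeomorphic to $\RR^{n-1}$ and $\RR$. The sets $\cF^s(x)=G\cF^{ss}(x)$ and $\cF^u(x)=G\cF^{uu}(x)$ are the leaves of the weak foliations. The map $(g,z)\mapsto gz$ from $G\times\cF^{uu}(x)$ to $\cF^u(x)$ is a covering for the leaf topology, and likewise on the stable side.
\item[(A2)] (Local product structure.) Denote by $\cF^i_\delta(x)$ the open ball of radius $\delta$ in $\cF^i(x)$. For $\delta$ small and $x,y$ close enough, $\cF^{ss}_\delta(x)\cap\cF^u_\delta(y)$ is a single point, depending continuously on $(x,y)$. The same holds for $\cF^{uu}$ and $\cF^s$.
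\item[(A3)] If $g\in G$ uniformly contracts $E^{ss}$ and uniformly expands $E^{uu}$, then the orbit of any fixed point of $g$ is compact.
\item[(A4)] If $\phi$ is $C^\infty$, the strong unstable leaves carry $G$-invariant complete affine structures. In particular $\Delta_x$ acts linearly on $\cF^{uu}(x)\approx\RR$.
\end{enumerate}

For $G=\RR^k$, (A3) is immediate: the fixed point set of $g$ is compact and invariant, and by hyperbolicity it is locally a piece of orbit. We denote by $d^{ss}$ the distance inside strong stable leaves. Fix a compact neighborhood $B$ of $e$ in $G$, and $T_0$ such that, for $b\in B$ and $T\geq T_0$, the element $ba^T$ contracts $E^{ss}$ and expands $E^{uu}$ by a factor at least $2$.

\begin{lemma}\label{le:closing}
Let $g=ba^T$ with $b\in B$ and $T\geq T_0$, and suppose that $gx\in\cF^{ss}(x)$. Then $g^jx$ converges to a fixed point $p$ of $g$. The orbit $Gp$ is compact and $Gp\cap\cF^{ss}(p)=\{p\}$. Moreover, such a pair $(g,x)$ always exists.
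\end{lemma}

\begin{proof}
The element $g$ is a contraction of the complete space $\cF^{ss}(x)$, which gives $p$. By (A3), $Gp$ is a compact submanifold. Since it is transverse to $\cF^{ss}$, it meets a small ball $\cF^{ss}_\delta(p)$ only at $p$. Iterating $g$, it meets the whole leaf only at $p$.

For the last assertion, take a recurrent point $x_0$ of $(a^{-t})$, and a large $T$ with $a^{-T}x_0$ close to $x_0$. The map $a^{-T}$, followed by the projection along local weak stable leaves, sends a compact arc of $\cF^{uu}(x_0)$ into itself. Let $z$ be a fixed point and $x=a^{-T}z$. Then $x\in b\cF^{ss}(a^Tx)$ for some $b\in B$.
\end{proof}

\subsection{Lifting paths}

Paths in a weak unstable leaf are understood to be continuous for the leaf topology.

\begin{definition}
Let $\gamma$ be a path in a weak unstable leaf, defined on $[0,1]$, and let $y\in\cF^{ss}(\gamma(0))$. A \textit{lift of $\gamma$ from $y$} is a path $\gamma_y$ in $\cF^u(y)$ such that $\gamma_y(0)=y$, $\gamma_y(t)\in\cF^{ss}(\gamma(t))$ for all $t$, and $d^{ss}(\gamma_y(t),\gamma(t))$ is bounded.
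\end{definition}

\begin{lemma}\label{le:lift}\
\begin{enumerate}
\item Two lifts of $\gamma$ which agree at one time agree at all times.
\item For every $R>0$ there is $\eta>0$ such that every path $\gamma$ of diameter less than $\eta$ in its leaf lifts from every point of $\cF^{ss}_R(\gamma(0))$.
\item The points from which $\gamma$ lifts form an open subset $U$ of $\cF^{ss}(\gamma(0))$. Each map $y\mapsto\gamma_y(t)$ is a homeomorphism from $U$ onto an open subset of $\cF^{ss}(\gamma(t))$. The distance $d^{ss}(\gamma_y(t),\gamma(t))$ is bounded when $y$ stays in a compact subset of $U$.
\item If $\gamma$ is an injective path in a strong unstable leaf, then $\gamma_y(t)=g(t)z(t)$, where $g$ is a path in $G$ starting at $e$ and $z$ is an injective path in $\cF^{uu}(y)$ starting at $y$. If $E^{uu}$ is oriented, $z$ and $\gamma$ run in the same direction.
\end{enumerate}
\end{lemma}

\begin{proof}
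Applying $a^T$ with $T$ large makes all the stable distances involved as small as we wish. Then (1) and (2) follow from (A2). For (3), subdivide a lift $\gamma_{y_0}$ into small paths. By (A2), it lifts from every $y$ near $y_0$, to a nearby path depending continuously on $y$, and this path is also a lift of $\gamma$. The inverse map is obtained by running $\gamma$ backwards. In (4), the decomposition is given by the covering in (A1). Locally, $z$ is obtained from $\gamma$ by sliding along weak stable plaques and applying elements of $G$. So $z$ is locally injective and has the stated direction, and a locally injective path in a line is injective.
\end{proof}

\subsection{Anosov actions on tori}

We will need three results from the literature.

\begin{enumerate}
\item[(T1)] (Franks, Newhouse \cite{Fr,Ne}, Walters \cite{Wa}.) A $C^1$ Anosov diffeomorphism of a closed connected $n$-manifold, with unstable bundle of dimension one, is topologically conjugate to a hyperbolic automorphism $A$ of $\TT^n$. Every homeomorphism of $\TT^n$ commuting with $A$ is affine.
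\item[(T2)] (Rodriguez Hertz, Wang \cite[Theorem 1.1]{RHW}.) Consider a $C^\infty$ action of $\ZZ^k$, $k\geq 2$, on a torus endowed with any smooth structure, and assume that some element is an Anosov diffeomorphism. Let $\rho$ be the affine action to which it is topologically conjugate. If $\rho$ has no rank one factor, then the action is $C^\infty$ conjugate to $\rho$. Here a rank one factor is a nontrivial quotient torus on which a finite index subgroup acts through a cyclic group.
\item[(T3)] (Journ\'e \cite{Jo}.) Given two transverse continuous foliations with uniformly $C^\infty$ leaves, a function which is uniformly $C^\infty$ along the leaves of both is $C^\infty$.
\end{enumerate}

\subsection{Examples}

\subsubsection{Affine suspensions}\label{sub:susp}
Let $P$ be a lattice in $\RR^k$ and $\rho$ an action of $P$ on a manifold $\Sigma$. Its \textit{suspension} is the action of $\RR^k$, by translation on the first factor, on the quotient of $\RR^k\times\Sigma$ by the relations $(v+w,x)\sim(v,\rho(w)x)$, $w\in P$. We call it an \textit{affine suspension} if $\Sigma=\TT^n$, the action $\rho$ is faithful and affine, and the linear part of some $\rho(w)$ is hyperbolic with exactly one eigenvalue outside the unit circle.

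Affine suspensions are faithful Anosov actions of codimension one. They exist whenever $k\leq n-1$. Indeed, let $K$ be a totally real number field of degree $n$. By Dirichlet's theorem it has a unit with exactly one conjugate of modulus larger than $1$, and all the others of modulus smaller than $1$. Take a free abelian group of units of rank $k$ containing it, acting on the quotient of $K\otimes\RR$ by the ring of integers.

\subsubsection{Nil-extensions}
Following \cite{BM3}, let $H$ be a closed connected normal subgroup of $G$. Assume that its orbits are the fibers of a fibration $M\to\overline M$, and that the lattice $H\cap\Delta_x$ depends continuously on $x$. Then $\phi$ is called a \textit{Nil-extension} over the induced action of $G/H$ on $\overline M$.

\section{The weak foliations are minimal}\label{sec:minimal}

\begin{proposition}\label{pro:minimal}
Every leaf of $\cF^s$ and every leaf of $\cF^u$ is dense in $M$.
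\end{proposition}

Passing to a double covering, we may assume in this section that $E^{uu}$ is oriented. We argue by contradiction: let $X$ be a nonempty closed $\cF^s$-saturated set different from $M$. Let $X_\infty$ be the set of points $x\in X$ such that the open positive half of $\cF^{uu}(x)$ is disjoint from $X$.

\begin{lemma}\label{le:boundary}
For one of the two orientations of $E^{uu}$, there is a point $p$ such that $\cF^{ss}(p)\cap X_\infty=\{p\}$.
\end{lemma}

\begin{proof}
The set $X$ is not open. By (A2), some strong unstable leaf meets both $X$ and its complement. So, for a suitable orientation, some $x_0\in X$ is the origin of a positive arc with no other point in $X$.

If the open positive half-leaf of a point meets $X$, then so does the open positive half-leaf of every nearby point, within a bounded distance. Hence $X_\infty$ is closed, and it contains the limit points of $a^tx_0$ as $t\to+\infty$. It is also $G$-invariant.

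Let $x,x'$ be two close points of $X_\infty$. If their local weak stable leaves were distinct, one of these leaves would cross the positive half-leaf of the other point. This is impossible, so
\begin{equation}\label{eq:close}
x'\in b\,\cF^{ss}_\delta(x)\quad\text{for some $b$ close to $e$.}
\end{equation}
Apply this to a recurrent point $x\in X_\infty$ of $(a^t)$ and to $x'=a^Tx$. By Lemma \ref{le:closing} we obtain a point $p\in X_\infty$, fixed by an element $g$ which contracts $\cF^{ss}(p)$, and such that $Gp\cap\cF^{ss}(p)=\{p\}$.

Suppose that $y\neq p$ lies in $\cF^{ss}(p)\cap X_\infty$. The points $y_j=g^{-j}y$ belong to $X_\infty$ and go to infinity in $\cF^{ss}(p)$. Take a subsequence converging in $M$. For large $i,j$ in it, \eqref{eq:close} gives $y_j\in b\cF^{ss}_\delta(y_i)$ with $b$ close to $e$. This $b$ preserves $\cF^{ss}(p)$, so it fixes $p$, and $b=e$ by local freeness. Thus the subsequence is bounded in $\cF^{ss}(p)$, a contradiction.
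\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:minimal}]
Call \textit{gap} an injective positive path in a strong unstable leaf which meets $X$ exactly at its two endpoints. In the decomposition $\gamma_y=gz$ of Lemma \ref{le:lift}(4), the points $z(t)$ and $\gamma(t)$ lie in the same weak stable leaf. Hence $z$ is a gap if $\gamma$ is a gap.

Let $p$ be given by Lemma \ref{le:boundary}, and let $y\in\cF^{ss}(p)\setminus\{p\}$. A short positive arc issued from $p$ lifts from $y$, so a short positive arc issued from $y$ has no other point in $X$. Since $y\notin X_\infty$, the point $y$ is the origin of a gap $\gamma^y$, unique up to parametrization.

Write $y\sim y'$ if $\gamma^y$ lifts from $y'$. The lift then has the form $g(t)\gamma^{y'}(t)$, and $g(t)^{-1}\gamma^y(t)$ is a lift of $\gamma^{y'}$ from $y$. If moreover $\gamma'$ is a lift of $\gamma^{y'}$ from $y''$, then $g(t)\gamma'(t)$ is a lift of $\gamma^y$ from $y''$. So $\sim$ is an equivalence relation. Its classes are open by Lemma \ref{le:lift}(3), and $\cF^{ss}(p)\setminus\{p\}$ is connected because $n\geq 3$. Consequently one gap $\gamma$ lifts from every point of $\cF^{ss}(p)\setminus\{p\}$.

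We claim that $\gamma$ also lifts from $p$. Let $t_*>0$ be the supremum of the $t$ such that $\gamma|_{[0,t]}$ lifts from $p$. For $t<t_*$, the map $\Psi_t(y)=\gamma_y(t)$ is an open embedding of $\cF^{ss}(p)$ into $\cF^{ss}(\gamma(t))$. Let $D\subset\cF^{ss}(p)$ be a closed disc with $p$ in its interior. By Lemma \ref{le:lift}(3), there is $R$ such that $\Psi_t(\partial D)\subset\cF^{ss}_R(\gamma(t))$ for all $t$.

There is $R'$ such that every ball $\cF^{ss}_R(x)$ is contained in a closed topological disc $D_x\subset\cF^{ss}_{R'}(x)$: take the image of a small disc by $a^{-T}$. The complement of $D_{\gamma(t)}$ in its leaf is connected and unbounded. It avoids the frontier of the compact set $\Psi_t(D)$, so it avoids $\Psi_t(D)$. Therefore $\Psi_t(p)\in\cF^{ss}_{R'}(\gamma(t))$ for all $t<t_*$. By Lemma \ref{le:lift}(2), the lift from $p$ extends to a neighborhood of $t_*$ in $[0,1]$. This proves the claim.

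It follows that $p$ is the origin of a gap, contrary to $p\in X_\infty$. Hence $\cF^s$ is minimal.

Now let $Y$ be a nonempty closed $\cF^u$-saturated set, and $U_R=\bigcup_{y\in Y}\cF^{ss}_R(y)$. These sets are open by (A2). Their union is $\cF^s$-saturated, so it is equal to $M$. By compactness, $M=U_R$ for some $R$. Applying $a^t$, every point is within distance $CRe^{-\kappa t}$ of $Y$. Thus $Y=M$.
\end{proof}

\section{Faithful actions of $\RR^k$}\label{sec:abelian}

This section is devoted to the following statement.

\begin{theorem}\label{thm:main}
Let $\phi$ be a faithful $C^1$ Anosov action of $\RR^k$ of codimension one, with $k\geq 2$, on a closed connected manifold $M$ of dimension $n+k$, $n\geq 3$. Then there are an affine suspension $M_\rho$ and a homeomorphism $\Phi:M\to M_\rho$ such that $\Phi(vx)=v\Phi(x)$ for all $v\in\RR^k$ and $x\in M$. If $\phi$ is $C^\infty$, then $\Phi$ can be chosen to be a $C^\infty$ diffeomorphism.
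\end{theorem}

We keep these hypotheses until the end of the section, and make no orientability assumption. Fix a point $p$ as in Lemma \ref{le:closing}. Its isotropy group is a lattice in $\RR^k$. Let $\Lambda$ be the subgroup, of index at most two, which preserves the orientation of $\cF^{uu}(p)$.

\subsection{The strong stable holonomy}

Choose a homeomorphism $u:\RR\to\cF^{uu}(p)$ with $u(0)=p$, and set
$$\sigma:\RR\times\RR^k\to\cF^u(p),\qquad \sigma(t,v)=v\,u(t).$$
By (A1) this is a covering map, and by Proposition \ref{pro:minimal} its image is dense in $M$.

\begin{definition}
A \textit{holonomy} is a map $h:I\times\RR^k\to\RR\times\RR^k$ of the form
$$h(t,v)=(f(t),\,v+c(t)),$$
where $I$ is an open interval, $f$ and $c$ are continuous, $f$ is injective, and $\sigma(f(t),c(t))$ belongs to $\cF^{ss}(u(t))$ and is at locally bounded $d^{ss}$-distance from $u(t)$. We write $h=(f,c)$ and say that $h$ is defined on $I$.
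\end{definition}

The inverse of a holonomy is a holonomy. So is a composition of holonomies, on any open interval where it is defined. Holonomies commute with the \textit{vertical translations} $(t,v)\mapsto(t,v+w)$. For $\lambda\in\Lambda$, define $f_\lambda$ by $\lambda u(t)=u(f_\lambda(t))$. Then
$$d_\lambda=(f_\lambda,-\lambda)$$
satisfies $\sigma\circ d_\lambda=\sigma$, so it is a holonomy defined on $\RR$.

\begin{lemma}\label{le:free}
There is $\varepsilon_0>0$ such that the following hold.
\begin{enumerate}
\item If $\sigma(\xi)$ and $\sigma(\xi')$ lie in the same strong stable leaf, some holonomy maps $\xi$ to $\xi'$.
\item If $|v|<\varepsilon_0$ and $vx\in\cF^{ss}(x)$ for some $x\in M$, then $v=0$.
\item If a holonomy $(f,c)$ satisfies $f(t_0)=t_0$ and $|c(t_0)|<\varepsilon_0$ for some $t_0$, then it is the identity on its whole domain.
\end{enumerate}
\end{lemma}

\begin{proof}
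Item (1) follows from Lemma \ref{le:lift}(2) and (4), applied to the two short strong unstable arcs issued from $\sigma(\xi)$.

By compactness and local freeness, there is $\varepsilon_0$ such that no $v$ with $0<|v|<\varepsilon_0$ has a fixed point. If $vx\in\cF^{ss}(x)$, the distance between $va^tx=a^tvx$ and $a^tx$ tends to $0$. So $v$ fixes every limit point of $a^tx$, which gives (2).

In (3) we have $c(t_0)=0$ by (2). Thus $t\mapsto\sigma(f(t),c(t))$ and $t\mapsto\sigma(t,0)$ are two lifts of $u$ which agree at $t_0$. They coincide by Lemma \ref{le:lift}(1). Since $\sigma$ is a covering, $(f(t),c(t))=(t,0)$ for all $t$.
\end{proof}

\subsection{An affine parameter on the strong unstable leaf}

\begin{proposition}\label{pro:param}
There are a linear form $\chi$ on $\RR^k$ and a choice of $u$ such that, for every holonomy $(f,c)$, the function $f$ is $C^1$ and
\begin{equation}\label{eq:der}
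|f'(t)|=e^{-\chi(c(t))}.
\end{equation}
In particular $f_\lambda(t)=e^{\chi(\lambda)}t$ for $\lambda\in\Lambda$. Moreover, $\chi(\Lambda)$ is dense in $\RR$.
\end{proposition}

\begin{proof}
Since $\cF^u(p)$ is dense, (A2) and compactness provide a compact set $K\subset\RR\times\RR^k$ such that every ball $\cF^{ss}_1(x)$ meets $\sigma(K)$. By Lemma \ref{le:free}(1), every point of $\RR\times\RR^k$ is sent into $K$ by some holonomy.

\smallskip
\noindent\textit{Step 1: there is a nonzero Radon measure on $\RR\times\RR^k$ invariant under all holonomies.}
Let $L$ be a strong stable leaf, $L_R$ the ball of radius $R$ about a base point of $L$, and $V(R)$ its volume. For some $T=O(\log R)$, the set $a^TL_R$ lies in a unit ball. So $V$ grows at most polynomially, and there are $R_j>j$ such that $V(R_j+j)/V(R_j-j)\to 1$. Set
$$m_j=\frac1{V(R_j)}\sum_{\xi\in\sigma^{-1}(L_{R_j})}\delta_\xi .$$

Let $K'$ be compact. By (A2), a unit ball of $L$ contains $\sigma(\xi)$ for a bounded number of $\xi\in K'$. Hence, for any $E\subset L$, the number of $\xi\in K'$ with $\sigma(\xi)\in E$ is at most a constant times the volume of the $1$-neighborhood of $E$. In particular $m_j(K')$ is bounded. The unit balls centered at the points of $\sigma(K)\cap L_{R_j}$ cover $L_{R_j-1}$, so $m_j(K)$ is bounded from below. A subsequence therefore converges vaguely to a nonzero Radon measure.

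On a compact subset of its domain, a holonomy moves $\sigma(\xi)$ by a $d^{ss}$-distance less than some $\ell$. Its failure to preserve $m_j$ comes only from the points sent by $\sigma$ into $L_{R_j+\ell}\setminus L_{R_j-\ell}$. Their mass tends to $0$ by the choice of $R_j$, so the limit is invariant.

\smallskip
\noindent\textit{Step 2: the measure can be chosen of the form $\mu\otimes e^{\chi(v)}dv$.}
Let $\cK$ be the cone of invariant Radon measures, and let $\psi\geq 0$ be a continuous function with compact support which is positive on $K$. Every point has a neighborhood that some holonomy sends into a set $\{\psi>\varepsilon\}$. So on $\cK$ the mass of any given compact set is bounded by a constant times $m(\psi)$. Hence $\{m\in\cK: m(\psi)=1\}$ is a compact convex base of $\cK$ for the vague topology.

Vertical translations preserve $\cK$. Let $\cK'$ be a nonzero closed convex subcone preserved by all of them. By the Schauder--Tychonoff theorem, any given vertical translation has an eigenvector in $\cK'$. By commutativity, the corresponding eigenspace meets $\cK'$ in a subcone of the same kind. Apply this successively to a dense sequence of translations, and intersect the compact bases. We get $m\in\cK\setminus\{0\}$ which is an eigenvector for this sequence, and by continuity for all vertical translations.

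The eigenvalue is a continuous character of $\RR^k$. So $m=\mu\otimes e^{\chi(v)}dv$, with $\chi$ linear and $\mu$ a Radon measure on $\RR$. The invariance of $m$ under $(f,c)$ reads
\begin{equation}\label{eq:conformal}
\mu(f(J))=\int_Je^{-\chi(c(t))}\,d\mu(t)\qquad\text{for every Borel set } J\subset I.
\end{equation}

\smallskip
\noindent\textit{Step 3: $\mu$ has full support and no atom.}
Let $t\in\operatorname{supp}\mu$ and let $J$ be an open interval. The dense leaf $\cF^s(u(t))$ meets $u(J)$, so some holonomy has $f(t)\in J$. By \eqref{eq:conformal}, $\mu(J)>0$.

Suppose that $\mu(\{t\})>0$. The unbounded leaf $\cF^{ss}(u(t))$ contains $\sigma(t_i,v_i)$ for infinitely many distinct $(t_i,v_i)\in K$. By Lemma \ref{le:free}(2), each value of $t_i$ occurs only finitely many times. By \eqref{eq:conformal}, $\mu(\{t_i\})=e^{-\chi(v_i)}\mu(\{t\})$ is bounded from below. This contradicts the local finiteness of $\mu$.

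\smallskip
\noindent\textit{Step 4: conclusion.}
By Lemma \ref{le:closing}, some $\lambda_0\in\Lambda$ expands $\cF^{uu}(p)$. By \eqref{eq:conformal} it multiplies $\mu$-masses by $e^{\chi(\lambda_0)}$, and this factor exceeds $1$ because $\mu$ has full support. So both half-lines have infinite mass, and we can choose $u$ so that $\mu$ is Lebesgue measure. Then \eqref{eq:conformal} gives \eqref{eq:der}.

If $\lambda\in\Lambda$ and $\chi(\lambda)=0$, then $\lambda$ fixes $\cF^{uu}(p)$ pointwise. It then fixes the dense leaf $\cF^u(p)$ pointwise, and $\lambda=0$ because $\phi$ is faithful. Thus $\chi(\Lambda)$ is a subgroup of $\RR$ of rank $k\geq 2$, and it is dense.
\end{proof}

\subsection{The strong foliations are jointly integrable}

From now on $u$ is given by Proposition \ref{pro:param}. Let $h=(f,c)$ be a holonomy defined on $I$, let $\lambda\in\Lambda$, and put $s=\chi(\lambda)$. A direct computation gives $h^{-1}d_\lambda h\,d_\lambda^{-1}=(F_s,C_s)$, where
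\begin{equation}\label{eq:comm}
F_s(t)=f^{-1}\big(e^sf(e^{-s}t)\big),\qquad C_s(t)=c(e^{-s}t)-c(F_s(t)).
\end{equation}
The point is that the large vector $\lambda$ has cancelled. For small $s$, this holonomy is defined on any given relatively compact open subinterval of $I$, and it converges uniformly to the identity as $s\to 0$. By \eqref{eq:der}, $F_s'$ also converges uniformly to $1$.

\begin{lemma}\label{le:translation}
For every $\tau\in\RR$ there are holonomies $g_i=(f_i,c_i)$, defined on intervals exhausting $\RR$, such that $f_i(t)\to t+\tau$ and $c_i(t)\to 0$ uniformly on compact sets.
\end{lemma}

\begin{proof}
We may assume $\tau\neq 0$. By density and (A2), $\cF^u(p)$ meets $\cF^{ss}(p)$ at a point $\sigma(b,v)\neq p$. Since $Gp\cap\cF^{ss}(p)=\{p\}$, we have $b\neq 0$. By Lemma \ref{le:free}(1) there is a holonomy $h=(f,c)$ with $f(0)=b$. Consider the commutators \eqref{eq:comm} on a fixed interval $J$ around $0$.

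The number $F_s(0)=f^{-1}(e^sb)$ is strictly monotone in $s$ and vanishes at $s=0$. As $\chi(\Lambda)$ is dense, we can choose $s_i\to 0$ in $\chi(\Lambda)$ such that $F_{s_i}(0)$ has the sign of $\tau$. We can then choose $\lambda_i\in\Lambda$ such that $r_i=e^{\chi(\lambda_i)}$ satisfies $r_iF_{s_i}(0)\to\tau$. Necessarily $r_i\to+\infty$. Let $g_i$ be the conjugate of $(F_{s_i},C_{s_i})$ by $d_{\lambda_i}$. It is defined on $r_iJ$, and
$$f_i(t)=r_iF_{s_i}(t/r_i),\qquad c_i(t)=C_{s_i}(t/r_i).$$
Thus $f_i(0)\to\tau$, while $f_i'\to 1$ and $c_i\to 0$ uniformly.
\end{proof}

\begin{lemma}\label{le:affine}
For every holonomy $h=(f,c)$, the function $f$ is affine.
\end{lemma}

\begin{proof}
Let $J$ be a compact interval in the domain of $h$. For small $\tau$, the function $\varphi_\tau(t)=f^{-1}(f(t)+\tau)$ is defined near $J$, and $|c-c\circ\varphi_\tau|<\varepsilon_0/2$ on $J$.

Suppose that $\varphi_\tau(t)-t$ is not constant on $J$, and choose $\beta$ strictly between its minimum and its maximum. Let $g_i$ and $g_i'$ be given by Lemma \ref{le:translation} for $\tau$ and $-\beta$. For large $i$, the holonomy $(\tilde f_i,\tilde c_i)=g_i'h^{-1}g_ih$ is defined near $J$, and it converges uniformly on $J$ to
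$$(\varphi_\tau-\beta,\ c-c\circ\varphi_\tau).$$
So for large $i$ the function $\tilde f_i(t)-t$ takes both signs on $J$, and $|\tilde c_i|<\varepsilon_0$ there. Then $\tilde f_i$ has a fixed point without being the identity, which contradicts Lemma \ref{le:free}(3).

Hence $f(t+\beta(\tau))=f(t)+\tau$ on $J$, where $\beta(\tau)$ describes a neighborhood of $0$ as $\tau$ varies. Differentiating in $t$, we see that $f'$ is locally constant.
\end{proof}

\begin{lemma}\label{le:constant}
For every holonomy $h=(f,c)$, the function $c$ is constant.
\end{lemma}

\begin{proof}
By Lemma \ref{le:affine}, the functions $F_s$ in \eqref{eq:comm} are translations. So the holonomies constructed in Lemma \ref{le:translation} have $f_i(t)=t+\tau_i$, with $\tau_i\to\tau$. Let $J$ be a relatively compact open subinterval of the domain of $h$. In what follows $\tau$ is small and $i$ is large.

Assume first that $f(t)=t+\beta$. On $J$, the commutator $h^{-1}g_i^{-1}hg_i$ has first component the identity, and second component
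$$c_i(t)+c(t+\tau_i)-c_i(t+\beta)-c(t).$$
This converges uniformly to $c(t+\tau)-c(t)$, which has norm less than $\varepsilon_0/2$. By Lemma \ref{le:free}(3), the commutator is trivial. In the limit, $c(t+\tau)=c(t)$ on $J$ for all small $\tau$. So $c$ is constant whenever $f$ is a translation. In particular each $c_i$ is constant.

Now let $f(t)=\alpha t+\beta$. On $J$ we have
$$h^{-1}g_ih=\big(t+\tau_i/\alpha,\ c(t)+c_i-c(t+\tau_i/\alpha)\big).$$
By the first case, the second component is constant. In the limit, $c(t+\tau/\alpha)-c(t)$ is independent of $t\in J$ for all small $\tau$. Since $c$ is continuous, it is affine: $c(t)=tw+w_0$ with $w,w_0\in\RR^k$.

Finally, apply the first case to \eqref{eq:comm}, with $s\in\chi(\Lambda)$ small and nonzero. Since $F_s$ is a translation, $C_s$ is constant. But its derivative is $(e^{-s}-1)w$. Hence $w=0$.
\end{proof}

For $v\in\RR^k$, let $X_v$ be the vector field generating the flow $x\mapsto(tv)x$. Let $\omega$ be the continuous $\RR^k$-valued $1$-form on $M$ which vanishes on $E^{ss}\oplus E^{uu}$ and satisfies $\omega(X_v)=v$.

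\begin{proposition}\label{pro:closed}
The form $\omega$ is locally the differential of a $C^1$ map. If $\phi$ is $C^\infty$, then $\omega$ is $C^\infty$.
\end{proposition}

\begin{proof}
Let $\delta$ be small, $x\in M$, $y\in\cF^{ss}_\delta(x)$ and $z\in\cF^{uu}_\delta(x)$. The lift from $y$ of the arc from $x$ to $z$ ends at a point $\nu q$. Here $q=q(y,z)$ lies in the local strong unstable leaf of $y$, and $\nu=\nu(x,y,z)\in\RR^k$ is small. By (A2), $\nu$ is continuous.

If $x$ and $y$ belong to $\cF^u(p)$, the lift is described by a holonomy, and $\nu=0$ by Lemma \ref{le:constant}. Such triples are dense. Indeed, approximate $x$ and $y$ by points $x_i$ and $y_i'$ of $\cF^u(p)$, and replace $y_i'$ by the intersection of its local weak unstable leaf with the local strong stable leaf of $x_i$. Therefore $\nu$ vanishes identically. In other words, $q(y,z)$ lies both in the local strong unstable leaf of $y$ and in the local strong stable leaf of $z$.

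Fix $x$. By (A2), the map $(v,y,z)\mapsto v\,q(y,z)$ is a homeomorphism from a neighborhood of $(0,x,x)$ onto a neighborhood of $x$. Define $\theta(v\,q(y,z))=v$. This function is constant along local strong stable and strong unstable leaves, and its differential along orbits is $\omega$.

Two points at a small distance $r$ are joined by a path of length $O(r)$ made of a strong stable segment, an orbit segment and a strong unstable segment. The variation of $\theta$ along this path is the integral of $\omega$. Since $\omega$ is continuous, $\theta$ is differentiable and $d\theta=\omega$.

If $\phi$ is $C^\infty$, then $\theta$ is constant along $\cF^{uu}$. It is uniformly $C^\infty$ along $\cF^s$, since in the local coordinates $(v,y)\mapsto vy$ of a weak stable leaf it equals $v$ up to a constant. So $\theta$ is $C^\infty$ by (T3).
\end{proof}

\subsection{Faithful actions are affine suspensions}

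By Proposition \ref{pro:closed}, integration of $\omega$ along loops defines a homomorphism from $H_1(M;\ZZ)$ to $\RR^k$. Let $P$ be its image. It contains $\Lambda$, so it spans $\RR^k$.

Let $v_0$ be the vector such that $a^t=tv_0$. There is a closed cone $\cC$, with $v_0$ in its interior, and there are constants $C',\kappa'>0$ such that
\begin{equation}\label{eq:cone}
\|Dv|_{E^{ss}}\|\leq C'e^{-\kappa'|v|},\qquad \|D(-v)|_{E^{uu}}\|\leq C'e^{-\kappa'|v|}\qquad (v\in\cC).
\end{equation}
To see this, write $v=tv_0+w$ with $|w|$ a small multiple of $t$, and note that $\|Dw\|$ grows at most exponentially in $|w|$.

\begin{lemma}\label{le:lattice}
The group $P$ is a lattice in $\RR^k$.
\end{lemma}

\begin{proof}
It suffices to show that $\dim H_1(M;\RR)=k$.

Write $\omega$ as the sum of a smooth closed form and the differential of a $C^1$ map. Smooth this map, and add a small closed form so as to make the periods rational. For any $\eta>0$ we obtain a smooth closed $\RR^k$-valued form $\omega'$, with period group $P'\subset\QQ^k$, such that $|\omega'(X_v)-v|\leq\eta|v|$ everywhere. We take $\eta$ small with respect to $\cC$.

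No nonzero linear combination of the components of $\omega'$ has a zero, so none is exact. Hence $P'$ spans $\RR^k$ and is a lattice. Integrating $\omega'$ gives a fibration $\theta':M\to\RR^k/P'$, transverse to the orbits. It is onto on fundamental groups, so its fibers are connected. Let $\Sigma'$ be a fiber.

For $x\in M$, let $\Theta_x:\RR^k\to\RR^k$ be the primitive, vanishing at $0$, of the pull-back of $\omega'$ by $v\mapsto vx$. Its derivative is everywhere $\eta$-close to the identity. So $\Theta_x$ is a diffeomorphism, and $|\Theta_x(v)-v|\leq\eta|v|$. Since $\Theta_x(v+v')=\Theta_x(v)+\Theta_{vx}(v')$, the formula
$$S_w(x)=\Theta_x^{-1}(w)\,x$$
defines a $C^1$ action of $\RR^k$ on $M$. It satisfies $\theta'\circ S_w=\theta'+w$.

Choose $w\in P'\setminus\{0\}$ whose direction is $\eta$-close to that of $v_0$. Then $S_w$ preserves $\Sigma'$. For $j\geq 1$, the vector $v_j=\Theta_x^{-1}(jw)$ lies in $\cC$, and $|v_j|\geq j|w|/2$. Identify $T\Sigma'$ with $TM/T\cO\approx E^{ss}\oplus E^{uu}$. Then the derivative of $S_w^j$ at $x$ is the derivative of the element $v_j$. By \eqref{eq:cone}, $S_w|_{\Sigma'}$ is an Anosov diffeomorphism with one-dimensional unstable bundle. By (T1), $(S_w)_*-\mathrm{id}$ is invertible on $H_1(\Sigma';\RR)$.

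Let $\iota:\Sigma'\to M$ be the inclusion. As $S_w$ is homotopic to the identity in $M$, we have $\iota_*\circ((S_w)_*-\mathrm{id})=0$, whence $\iota_*=0$. We conclude with the exact sequence
$$H_1(\Sigma';\RR)\to H_1(M;\RR)\to H_1(\RR^k/P';\RR)\to 0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{le:lattice}, integrating $\omega$ gives a $C^1$ fibration $\theta:M\to\RR^k/P$ with connected fibers, such that $\theta(vx)=\theta(x)+v$. The fiber $\Sigma=\theta^{-1}(0)$ is tangent to $E^{ss}\oplus E^{uu}$ and is preserved by $P$. The map $(v,x)\mapsto vx$ identifies $\phi$ with the suspension of the action of $P$ on $\Sigma$. This action of $P$ is faithful, since $\phi$ is.

By \eqref{eq:cone}, a nonzero element of $P\cap\cC$ acts on $\Sigma$ as an Anosov diffeomorphism with one-dimensional unstable bundle. By (T1), a homeomorphism $\Sigma\to\TT^n$ conjugates this element to a hyperbolic automorphism $A$, with exactly one eigenvalue outside the unit circle. The same homeomorphism conjugates the action of $P$ to an affine action $\rho$. Suspending it gives $\Phi$.

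Let $\rho_0:P\to\mathrm{GL}(n,\ZZ)$ be the linear part of $\rho$. An element of its kernel acts as a translation commuting with $A$, hence has finite order. Since $P$ is torsion free and $\rho$ is faithful, $\rho_0$ is injective.

The characteristic polynomial of $A$ is irreducible over $\QQ$. Indeed, a nonconstant monic integral factor has constant term $\pm1$ and no root of modulus one, so it vanishes at the unique eigenvalue outside the unit circle; and that eigenvalue is simple. Thus $A$ preserves no proper subtorus of positive dimension. On any nontrivial quotient torus, the linear part of the induced action is therefore conjugate to $\rho_0$ over $\QQ$. As $k\geq 2$, the action $\rho$ has no rank one factor.

If $\phi$ is $C^\infty$, then so are $\theta$ and $\Sigma$, by Proposition \ref{pro:closed}. By (T2), the action of $P$ on $\Sigma$ is $C^\infty$ conjugate to $\rho$, and the suspensions are $C^\infty$ conjugate.
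\end{proof}

\begin{corollary}\label{cor:rank}
For $k\geq 2$ and $n\geq 3$, a faithful Anosov action of $\RR^k$ of codimension one exists on some closed manifold of dimension $n+k$ if and only if $k\leq n-1$.
\end{corollary}

\begin{proof}
In the proof above, the centralizer of $A$ in $M_n(\QQ)$ is the field $\QQ[A]$, of degree $n$. So $\rho_0$ embeds $P$ into the group of units of this field, which has rank at most $n-1$. The converse is in \S\ref{sub:susp}.
\end{proof}

\begin{remark}
A finite index subgroup of $P$ fixes a fixed point of $A$, so $\rho$ is linear on such a subgroup. It need not be linear on the whole of $P$ (compare \cite{Hur}). Let $A,A'$ generate a linear example of rank two from \S\ref{sub:susp}, with $A$ hyperbolic of codimension one. After taking powers, $A$ has a fixed point $q\neq 0$, and $A'$ is the identity on the fixed points of $A$. Then $x\mapsto Ax$ and $x\mapsto A'x+q$ commute and have no common fixed point.
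\end{remark}

\section{Actions of nilpotent Lie groups}\label{sec:nil}

\begin{theorem}\label{thm:nil}
Let $\phi$ be a $C^\infty$ Anosov action of codimension one of a simply connected nilpotent Lie group $G$ of dimension $k$ on a closed connected manifold of dimension $n+k$, $n\geq 3$. Assume that $E^{uu}$ is orientable, which can always be arranged by a double covering. Then $\phi$ is a Nil-extension over
\begin{enumerate}
\item either a codimension one Anosov flow on a closed manifold of dimension $n+1$,
\item or an action of $\RR^r$, with $2\leq r\leq n-1$, which is $C^\infty$ conjugate to an affine suspension with fiber $\TT^n$.
\end{enumerate}
\end{theorem}

The reduction to an abelian group is due to Barbot and Maquera \cite[Theorem 5]{BM3}. We need a version with a faithful base, in which the role of the orientation is explicit, so we include a proof.

Let $p$ be as in Lemma \ref{le:closing}. By (A4) and orientability, the lattice $\Delta_p$ acts on $\cF^{uu}(p)$ through a group of positive dilations. This group is nontrivial, hence isomorphic to $\ZZ^r$ for some $r\geq 1$. The homomorphism $\Delta_p\to\ZZ^r$ extends to a continuous surjective homomorphism $G\to\RR^r$ \cite[Theorem 2.11]{Ra}. Its kernel $H$ is connected and normal. The group $H\cap\Delta_p$ is a lattice in $H$, and it fixes $\cF^{uu}(p)$ pointwise.

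Fix a Haar measure on $H$; it is invariant under conjugation by $G$. Let $\operatorname{vol}(x)\in(0,+\infty]$ be the volume of the orbit $Hx$. The function $\operatorname{vol}$ is $G$-invariant.

\begin{lemma}\label{le:volume}
The function $\operatorname{vol}$ is finite and constant.
\end{lemma}

\begin{proof}
The number $\operatorname{vol}(x)$ is the supremum of the measures of the compact sets $Q\subset H$ on which $h\mapsto hx$ is injective. By local freeness, this injectivity persists at nearby points. So $\operatorname{vol}$ is lower semicontinuous. The closed set $\{\operatorname{vol}\leq\operatorname{vol}(p)\}$ contains $\cF^u(p)$, hence is all of $M$. Lattices in $H$ are cocompact \cite[Theorem 2.1]{Ra}, so every $H$-orbit is a compact submanifold.

Let $h\in H\cap\Delta_x$. It acts on $\cF^{uu}(x)$ as a positive dilation. If this dilation were nontrivial, then for $z\neq x$ in $\cF^{uu}(x)$ the iterates of $z$ under $h$ or $h^{-1}$ would converge to $x$ along $\cF^{uu}(x)$. But they lie in the compact submanifold $Hz$, which is transverse to $E^{uu}$. So $h$ fixes $\cF^{uu}(x)$ pointwise.

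Thus $H\cap\Delta_x$ is constant along strong unstable leaves, and $\operatorname{vol}$ is constant along weak unstable leaves. Its sublevel sets are closed and $\cF^u$-saturated. By Proposition \ref{pro:minimal}, $\operatorname{vol}$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Let $V$ be the common volume of the $H$-orbits, and let $x\in M$. Choose a compact set $Q\subset H$, of measure larger than $V/2$, on which $h\mapsto hx$ is injective. If $D$ is a small open disc through $x$, transverse to the $H$-orbits and of complementary dimension, then $(h,y)\mapsto hy$ is injective on $Q\times D$. An orbit meeting $D$ twice would have volume larger than $V$. So every $H$-orbit meets $D$ at most once, and these discs form a smooth atlas of the orbit space $\overline M$.

By the volume bound and local freeness, the $H$-orbits have bounded intrinsic diameter. Hence the orbit relation is closed and $\overline M$ is Hausdorff. The projection $M\to\overline M$ is a proper submersion, hence a fibration.

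If $h\in H\cap\Delta_x$ and $y\in D$ is close to $x$, some $h'\in H$ close to $h$ sends $y$ into $D$, and then $h'y=y$. Conversely, limits of elements of $H\cap\Delta_y$, as $y\to x$, belong to $H\cap\Delta_x$. So these lattices vary continuously, and $\phi$ is a Nil-extension over the induced action of $G/H=\RR^r$ on $\overline M$.

The splitting is $H$-invariant, so it descends to $\overline M$. The induced action is therefore Anosov of codimension one, and $\dim\overline M=n+r$. The isotropy group of the image of $p$ is $\Delta_p/(H\cap\Delta_p)=\ZZ^r$, and it acts faithfully on the strong unstable leaf. Hence the induced action is faithful. If $r=1$, it is a flow. If $r\geq 2$, Theorem \ref{thm:main} and Corollary \ref{cor:rank} apply.
\end{proof}

\begin{remark}
The double covering cannot be avoided. Suspend the action of $\ZZ^2$ on $\TT^n$ generated by a hyperbolic automorphism $A$ of codimension one and by $-\mathrm{Id}$. This action of $\RR^2$ is not faithful. The only nontrivial connected subgroup with compact orbits is $\{0\}\times\RR$, and its isotropy jumps over the points $x=-x$. So neither alternative of Theorem \ref{thm:nil} holds.
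\end{remark}

\begin{remark}
Theorem \ref{thm:nil} does not extend to the Nil-Anosov actions of \cite{BM3}, where $G$ is arbitrary and $(a^t)$ lies in its nilradical. Let $\Gamma\subset\mathrm{PSL}(2,\RR)$ be a cocompact surface group. Let $\ZZ\times\Gamma$ act on $\TT^n$, the factor $\ZZ$ through $A$ and the factor $\Gamma$ through a homomorphism onto $\langle A\rangle$. The induced action of $\RR\times\mathrm{PSL}(2,\RR)$ is Nil-Anosov of codimension one. The orbits of $\mathrm{PSL}(2,\RR)$ are not all compact, so this action is not a Nil-extension over an action of an abelian group.
\end{remark}

\end{document}
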